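\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\lag}{\mathrm{lag}}
\newcommand{\convdist}{\stackrel{d}{\rightarrow}}

\begin{document}
\title{The continuum limit of explosive percolation with many choices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Achlioptas processes, in which a graph on $n$ vertices grows by adding, at each step, one of $r$ random edges. Let $\gamma=\log_2(3/2)=0.5849\ldots$. For every rule based on component sizes, a component with $k$ vertices has diameter $O(k^\gamma)$. The rules of explosive percolation show that this exponent is optimal. For the product and sum rules with $r\ge(\log n)^8$, the spanning tree built by the process, rescaled by $n^{-\gamma}$, converges along subsequences to explicit continuum trees that depend periodically on $\log_2 n$. Its large components converge to a self-similar tree of Hausdorff dimension $1/\gamma$. For the product rule with a large but fixed number of choices, we find many critical components of diameter at least $k^{\gamma-\delta}$, where $\delta\to0$ as $r\to\infty$. In particular, the geometry of this process is not Brownian.
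\end{abstract}

\section{Introduction}

\subsection*{Critical random graphs and the power of choice}

In the critical Erd\H{o}s--R\'enyi graph, a large component with $k$ vertices has diameter of order $k^{1/2}$. Addario-Berry, Broutin and Goldschmidt \cite{ABG}, building on Aldous \cite{Ald}, showed that the rescaled components converge to metric spaces made from the Brownian continuum random tree. The edges that join distinct components during the random graph process form the minimum spanning tree. This tree has diameter of order $n^{1/3}$ \cite{ABR} and a scaling limit of its own \cite{ABGM}. It is natural to ask which other geometries a mean-field phase transition can produce.

Achlioptas processes are the standard test case. Start from the empty graph $G_0$ on $[n]$. At each step, draw $r$ independent uniform \emph{candidates} from $[n]^2$, select one, and add it as an edge, allowing loops and repetitions. Write $G_m$ for the graph after $m$ steps. A \emph{size rule} makes the selection using only the sizes of the components that contain the $2r$ vertices. The \emph{product rule} and the \emph{sum rule} select the candidate for which the product, respectively the sum, of the two sizes is smallest. We call this quantity the \emph{score}, and break ties in favor of the earliest candidate. A step that joins two distinct components is a \emph{merger}. The edges added at mergers form a forest $F_m$, which eventually becomes a spanning tree $T_n$. For $r=1$ this is the minimum spanning tree.

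Rules that do not distinguish between sizes above a fixed bound have the Erd\H{o}s--R\'enyi phase transition \cite{BBW2,RWb}; see \cite{BBSW} for a general approach to their metric structure. The product and sum rules behave very differently, a phenomenon named \emph{explosive percolation} by Achlioptas, D'Souza and Spencer \cite{ADS} and surveyed in \cite{survey}. Riordan and Warnke proved that the transition is continuous for every fixed $r$ \cite{RW}, and that the component sizes are concentrated until the susceptibility diverges \cite{RWs}. These results concern sizes. Bhamidi, Budhiraja and Wang \cite{BBW1} raised the problem of proving convergence of the critical components of Achlioptas processes to random fractals. We know of no earlier theorem on distances under the product or sum rule. Throughout,
\[
\gamma=\log_2(3/2).
\]

\subsection*{The dyadic tree}

For $\xi\in[1,2)$ let $g_\xi=1+\mathbf 1_{[0,\xi-1)}$ on $[0,1)$. View the positive integers as a binary tree in which $t$ has children $2t$ and $2t+1$. For $t$ at level $l$, that is for $2^l\le t<2^{l+1}$, set
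\[
I_t=[t2^{-l}-1,(t+1)2^{-l}-1),\qquad m_t=\frac1\xi\int_{I_t}g_\xi .
\]
Then $m_1=1$, $m_t=m_{2t}+m_{2t+1}$ and $2^{-l-1}\le m_t\le2^{1-l}$.

Build a random tree $B_l$ on the integers of level $l$ as follows. For each $s<2^l$, join a level-$l$ descendant of $2s$ to one of $2s+1$, choosing all these endpoints independently with probability proportional to $m_t$. Sample independent vertices $V_1,V_2,\ldots$ with law $(m_t)$. For $a\ne b$, let $d_l(a,b)$ be the sum of $m_t^\gamma$ over the vertices $t$ of the path from $V_a$ to $V_b$. We will show that, as $l\to\infty$, the array $d_l$ converges in distribution to the distances between independent points of a random compact real tree with a probability measure of full support. This determines the law of the tree, which we call $\T_\xi$.

We call $\T=\T_1$ the \emph{dyadic tree}. It is made of two independent copies of itself, with masses multiplied by $1/2$ and distances by $2/3$, glued at a random point of each. Its Hausdorff dimension is $1/\gamma=1.7095\ldots$, whereas the Brownian tree has dimension $2$. Trees defined by such recursions are studied in \cite{AG,BS,ReWi}. The factor $3/2$ is familiar to physicists from the hierarchical model of cluster aggregation in high dimension \cite{BW,BJK}, where equal sizes are imposed by definition.

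\subsection*{The limit of an explosive process}

For a finite tree $A$, we write $cA$ for its vertex set with the graph distance multiplied by $c$ and the uniform probability measure. Convergence is for the Gromov--Hausdorff--Prokhorov topology \cite{Mie}.

\begin{thm}\label{thm:limit}
Consider the product rule or the sum rule with $r=r(n)\ge(\log n)^8$ choices.
\begin{enumerate}
\item If $n\to\infty$ in such a way that $n2^{-\lfloor\log_2n\rfloor}\to\xi\in[1,2)$, then $n^{-\gamma}T_n\convdist\T_\xi$.
\item Let $m=m(n)$ be a step, which may depend on the evolution of the component sizes, and let $A_n$ be the component of a uniform vertex in $F_m$. Suppose that, in probability, $|A_n|\to\infty$ and the largest component of $F_m$ has size $o(n)$. Then $|A_n|^{-\gamma}A_n\convdist\T$.
\end{enumerate}
\end{thm}

The trees $\T_1$ and $\T_{3/2}$ have different laws, so $n^{-\gamma}T_n$ does not converge along the full sequence of integers.

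\subsection*{The diameter of critical components}

The exponent $\gamma$ is the largest that a size rule can produce. In particular, the next theorem applies to the original product rule with $r=2$.

\begin{thm}\label{thm:upper}
There is an absolute constant $C$ such that, for every size rule and every $r$, we have $\E[\diam(T_n)]\le Cn^\gamma$. Moreover, with probability tending to one, every component $A$ of every $G_m$ has diameter at most $C|A|^\gamma\log n$.
\end{thm}

Our last result, and the hardest, is that a bounded number of choices already comes arbitrarily close to this bound.

\begin{thm}\label{thm:fixed}
For every $\delta\in(0,1/2)$ there is $r_0$ such that, for each fixed $r\ge r_0$, there is $k_0$ for which the product rule has the following property with probability tending to one. For every $k\in[k_0,n^{1-\delta}]$, there is a step at which no component is larger than $n^{1-\delta/2}$, and at least $nk^{-\delta}$ vertices lie in tree components with at most $k$ vertices and diameter at least $k^{\gamma-\delta}$. In particular, $\diam(T_n)\ge n^{\gamma-2\delta}$.
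\end{thm}

For $r=1$ the tree components are uniform trees, so the proportion of vertices in components of size at most $k$ and diameter at least $k^{0.55}$ decays faster than any power of $k$. Thus the Brownian picture of \cite{ABG} fails for the product rule with any sufficiently large fixed number of choices. We do not obtain a lower bound for $r=2$, nor a scaling limit for fixed $r$.

\subsection*{Plan of the paper}

Section~\ref{sec:gen} separates the sizes of the mergers from the positions of the edges and proves Theorem~\ref{thm:upper}. It also introduces the \emph{lag}, which measures how far the mergers are from being balanced. Section~\ref{sec:conv} shows that small lag forces convergence, and Section~\ref{sec:many} deduces Theorem~\ref{thm:limit}. Theorem~\ref{thm:fixed} is proved in Section~\ref{sec:fixed}. The letters $c$ and $C$ denote positive absolute constants that may change from line to line.

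\section{Genealogies and distances}\label{sec:gen}

A \emph{cluster} is a component of some $F_m$. The $2n-1$ clusters form a binary tree under inclusion, the \emph{genealogy}. The \emph{record} of the process lists, for each step, the components containing the $2r$ sampled vertices. It determines all the selections and the genealogy. Given the record, the endpoints of the edges added at mergers are independent, and uniform in the clusters being merged. In this section and the next we condition on the record.

Let $N(A)$ be the number of vertices on the path between two independent uniform vertices of a cluster $A$, and let $e(A)=\E[N(A)]$. Suppose that $A$ is formed from $A_1$ and $A_2$, and put $p=|A_1|/|A|$ and $\bar p=1-p$. Then $N(A)$ is distributed as $N(A_1)$, as $N(A_2)$, or as the sum of independent copies of the two, with probabilities $p^2$, $\bar p^2$ and $2p\bar p$. Hence
\begin{equation}\label{eq:rec}
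e(A)=(1-\bar p^2)\,e(A_1)+(1-p^2)\,e(A_2).
\end{equation}

\begin{lem}\label{lem:ineq}
For $0\le p\le1$, we have $\Phi(p):=(1-\bar p^2)p^\gamma+(1-p^2)\bar p^\gamma\le1$.
\end{lem}
\begin{proof}
We have $\Phi(p)=\psi(p)+\psi(1-p)$ with $\psi(p)=2p^{1+\gamma}-p^{2+\gamma}$. Both terms of $\psi$ have positive fourth derivative on $(0,1)$, and $\Phi'''(1/2)=0$ by symmetry. So $\Phi''$ decreases on $(0,1/2]$, and $\Phi$ is first convex and then concave there. The claim follows from $\Phi(0)=\Phi(1/2)=1$ and $\Phi'(1/2)=0$.
\end{proof}

\begin{lem}\label{lem:mgf}
We have $e(A)\le|A|^\gamma$, and $\E[\exp(N(A)/(8\sigma^\gamma))]\le5/4$ whenever $\sigma\ge|A|$.
\end{lem}
\begin{proof}
The first claim follows by induction from (\ref{eq:rec}). For the second, fix $\lambda>0$ and let $f(A)=\E[e^{\lambda N(A)}]-1$. We show by induction that $f(A)\le u+8u^2$ whenever $u=\lambda|A|^\gamma\le1/8$. This holds for single vertices. In general, taking $\bar p\le p$,
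\begin{align*}
f(A)&=(1-\bar p^2)f(A_1)+(1-p^2)f(A_2)+2p\bar pf(A_1)f(A_2)\\
&\le\Phi(p)u+8p^\gamma\Phi(p)u^2+8(p\bar p)^{1+\gamma}u^2 .
\end{align*}
Finally, $p^\gamma\le1-\gamma\bar p$ and $(p\bar p)^{1+\gamma}\le4^{-\gamma}\bar p=\frac49\bar p\le\gamma\bar p$.
\end{proof}

\begin{prop}\label{prop:net}
Let $A$ be a cluster with $x$ vertices. Then $\E[\exp(c\,\diam(A)/x^\gamma)]\le2$. Moreover, if $2^l<2x$, then $A$ contains at most $2^l$ disjoint clusters, each of size at least $x2^{-l}$, such that every vertex of $A$ is within distance $R_l$ of all the vertices of one of them, where $\E[R_l]\le C(l+1)2^{-\gamma l}x^\gamma$.
\end{prop}
\begin{proof}
Let $\sigma_l=x2^{-l}$. An \emph{$l$-seed} is a minimal cluster contained in $A$ of size at least $\sigma_l$. The $l$-seeds are disjoint and have size less than $2\sigma_l$. Mark an independent uniform vertex in each of them, and let $P_l$ be the set of marks. Then $P_0$ is a single point, and $P_l=A$ for the last admissible $l$.

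Put $\lambda_l=(2\sigma_l)^{-\gamma}/8$. For a cluster $B\subseteq A$ with $|B|\ge\sigma_l$, let $H(B)=\E[\exp(\lambda_ld(U,P_l\cap B))]$, where $U$ is uniform in $B$. We claim that $H(B)\le2|B|/\sigma_l$. For a seed this follows from Lemma~\ref{lem:mgf}. If both children $B_1,B_2$ of $B$ have size at least $\sigma_l$, then $H(B)\le\max(H(B_1),H(B_2))$. If $|B_2|<\sigma_l\le|B_1|=p|B|$, then a path from $U\in B_2$ enters $B_1$ at a uniform vertex after $N(B_2)$ steps, so
\[
H(B)\le(p+\tfrac54\bar p)H(B_1)\le H(B_1)/p.
\]
This proves the claim.

Each $(l+1)$-seed holds a proportion at least $2^{-l-1}$ of $A$. So $\Delta_l=\max_{w\in P_{l+1}}d(w,P_l)$ satisfies $\E[e^{\lambda_l\Delta_l}]\le2^{l+1}H(A)\le4^{l+1}$. By Jensen's inequality, the norm $\inf\{s:\E[e^{\Delta_l/s}]\le2\}$ is at most $C(l+1)\sigma_l^\gamma$. Every vertex lies within $\sum_{l'\ge l}\Delta_{l'}$ of $P_l$, and the case $l=0$ gives the first assertion. Applying that assertion to the $l$-seeds shows that their largest diameter has mean at most $C(l+1)\sigma_l^\gamma$. This gives the second.
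\end{proof}

Theorem~\ref{thm:upper} follows, by a union bound over the clusters, since distances in $G_m$ are at most those in $F_m$.

We now turn to lower bounds. When clusters of sizes $i\le j$ merge, we say that each vertex of the smaller one acquires a \emph{lag} of $\log(j/i)$. If $i=j$, either may be called the smaller. The lag of the merger is $i\log(j/i)$, and $\lag(A)$ is the total lag of the mergers that built $A$. Write $\|y\|$ for the distance from $y$ to $\mathbb Z$.

\begin{lem}\label{lem:lag}
Partition a cluster $A$ into earlier clusters. Let $A(v)$ be the one containing $v$, and let $\ell(v)$ be the lag acquired by $v$ between $A(v)$ and $A$. Then
\begin{equation}\label{eq:lag}
\frac{e(A)}{|A|^\gamma}\ge\frac1{|A|}\sum_{v\in A}\frac{e(A(v))}{|A(v)|^\gamma}\,e^{-\ell(v)} .
\end{equation}
In particular, $1-e(A)/|A|^\gamma\le\lag(A)/|A|$. Moreover, $|A|\cdot\|\log_2|A|\|\le5\,\lag(A)$.
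\end{lem}
\begin{proof}
By (\ref{eq:rec}), the coefficient of $e(A_1)/|A_1|^\gamma$ in $e(A)/|A|^\gamma$ is $p\cdot(2-p)p^\gamma$. The function $(2-p)p^\gamma$ is log-concave and equals $1$ at $p=1/2$ and at $p=1$, so it is at least $1$ on $[1/2,1]$. For $p\le1/2$ it is at least $(2p)^\gamma\ge2p\ge p/\bar p$. Induction gives (\ref{eq:lag}), and the partition into single vertices gives the next claim.

The last claim follows by induction from
\[
i\,\|\log_2(1+j/i)\|+j\,\|\log_2(1+i/j)\|\le5i\log(j/i),\qquad i\le j .
\]
Here the first term is at most $i\log_2(j/i)$. The second is at most $2i\log_2(j/i)$ if $j\le2i$, and at most $i/\log2$ if $j\ge2i$.
\end{proof}

The following deterministic estimate will control the lag in both regimes.

\begin{lem}\label{lem:quantile}
Consider an interval of steps, and a non-decreasing threshold $q=q_t\le b$ that is evaluated just before each step. Let $W$ be a set of vertices whose components have size at least $h$, and suppose that there are always at most $w$ vertices of $W$ in components of size less than $q$. Call a merger of sizes $i\le j$ \emph{proper} if $ij\le q^2$. Then
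\[
\sum_{\text{proper mergers}}\#\{\text{vertices of $W$ in the smaller cluster}\}\cdot\log\frac qi\ \le\ w\log\frac bh\,\Big(1+\log_2\frac bh\Big).
\]
The lag acquired by the vertices of $W$ in proper mergers is at most twice this bound.
\end{lem}
\begin{proof}
Write $\log(q/i)=\int_h^b\mathbf 1_{\{i<y\le q\}}\,dy/y$ and fix $y$. When $q$ first reaches $y$, at most $w$ vertices of $W$ lie in components smaller than $y$, and only these vertices contribute. Each contribution at least doubles the component of the vertex, so each vertex contributes at most $1+\log_2(b/h)$ times. Finally, $j/i\le(q/i)^2$ for a proper merger.
\end{proof}

\section{The limit of a balanced genealogy}\label{sec:conv}

\begin{prop}\label{prop:conv}
Fix $\xi\in[1,2)$, and let $A$ run through a sequence of clusters with given genealogies and sizes $x\to\infty$. Suppose that, for each $l$, the cluster $A$ eventually contains disjoint clusters $A_t$, $2^l\le t<2^{l+1}$, such that:
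\begin{enumerate}
\item $|A_t|/x\to m_t$;
\item apart from mergers with clusters disjoint from all the $A_t$, they are merged according to the first $l$ levels of the binary tree;
\item $\limsup x^{-1}\sum_t\lag(A_t)\le C2^{-l}$.
\end{enumerate}
Then $x^{-\gamma}A\convdist\T_\xi$.
\end{prop}
\begin{proof}
Fix $l$ and sample finitely many uniform vertices $U_a$ of $A$. With probability $1-o(1)$, these vertices and the endpoints of the $2^l-1$ edges joining the blocks $A_t$ all lie in $\bigcup_tA_t$. The list of blocks in which they lie converges in total variation to the data defining $B_l$ and $(V_a)$. Given this list, the points are independent and uniform in their blocks. So, for each pair $a\ne b$, the variable $d(U_a,U_b)+1$ is a sum of independent copies of $N(A_t)$, over the blocks $t$ on the path.

Let $w_t\le1$ be the probability that $t$ lies on the path from $V_a$ to $V_b$ in $B_l$. The argument for (\ref{eq:rec}), together with Lemma~\ref{lem:ineq}, gives $\sum_tw_tm_t^\gamma\le1$. By Lemma~\ref{lem:mgf}, the mean conditional variance of the sum is therefore at most
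\[
C\sum_t(w_t+o(1))|A_t|^{2\gamma}\le(C2^{-\gamma l}+o(1))\,x^{2\gamma}.
\]
By Lemma~\ref{lem:lag}, replacing each $e(A_t)$ by $|A_t|^\gamma$ changes its conditional mean by at most
\[
\sum_t|A_t|^{\gamma-1}\lag(A_t)\le(C2^{-\gamma l}+o(1))\,x^\gamma .
\]
Hence the Prokhorov distance between the laws of $(x^{-\gamma}d(U_a,U_b))$ and $(d_l(a,b))$ is at most $\eps_l+o(1)$, where $\eps_l\to0$. Both sequences of laws are therefore Cauchy, and they have the same limit.

By Proposition~\ref{prop:net}, the spaces $x^{-\gamma}A$ are tight. The same proposition shows that, for each $\eps>0$, the smallest mass of a ball of radius $\eps$ is bounded away from zero in probability. So every subsequential limit is a compact real tree whose measure has full support. The law of such a space is determined by its sampled distances \cite{GPW}, which completes the proof.
\end{proof}

Section~\ref{sec:many} provides sequences satisfying the hypotheses for each $\xi$, so the trees $\T_\xi$ exist. The dyadic tree needs only one hypothesis.

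\begin{prop}\label{prop:dyadic}
If $|A|\to\infty$ and $\lag(A)=o(|A|)$, then $|A|^{-\gamma}A\convdist\T$.
\end{prop}
\begin{proof}
Descend the genealogy from $A$, following the larger child for as long as it is at least twice the size of the smaller. The discarded children have total size at most $\lag(A)/\log2=o(|A|)$. At the merger where we stop, both sizes are of order $|A|$ and the lag is $o(|A|)$, so both sizes are $(1/2+o(1))|A|$. Iterating $l$ times gives the hypotheses of Proposition~\ref{prop:conv} with $\xi=1$.
\end{proof}

We can now justify the properties stated in the introduction. Let $Z$ be the distance between two random points of $\T$. It has mean $1$, and it is distributed as $\frac23Z_1$ or as $\frac23(Z_1+Z_2)$ with equal probabilities, where $Z_1,Z_2$ are independent copies of $Z$. It follows that $\Pp(Z=0)=0$ and
\[
\Pp(Z\le\eps)\le(\tfrac12+o(1))\,\Pp(Z\le\tfrac32\eps)\qquad\text{as }\eps\to0 .
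\]
Thus $\E[Z^{-s}]<\infty$ for $s<1/\gamma$, and the Hausdorff dimension is at least $1/\gamma$. The coverings of Proposition~\ref{prop:net} give the matching upper bound. In $\T_{3/2}$ the mean distance is $\Phi(1/3)=0.993\ldots$, so this tree does not have the law of $\T$.

\section{The limit of the spanning tree}\label{sec:many}

In this section $r\ge(\log n)^8$ and $\theta=(\log n)^{-3}$. Let $q$ be the least integer such that at least $\theta n$ vertices lie in components of size at most $q$. It is non-decreasing in time. The \emph{first phase} consists of the steps taken while $q\le\theta n/2$. At its end, call the components larger than $\theta n/2$ \emph{cores}, and use the same name for all later components that contain one. The vertices outside the cores at that time are \emph{dust}. There are fewer than $\theta n$ of them.

\begin{lem}\label{lem:good}
With probability tending to one, the following hold.
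\begin{enumerate}
\item Every merger of the first phase satisfies $ij\le q^2$, and every merger of two cores involves the two smallest core sizes.
\item For every $y$, the mergers with $j\le y$ have total lag at most $y+Cn/\log n$.
\item At the end of the first phase, every component has size at most $Cn/\log n$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix the current partition and a score $s$. Let $P$ be the probability that a candidate has score at most $s$ and joins distinct components. Let $Q$ be the probability that it has score at most $s$ and lies inside a component. A step is a merger of score greater than $s$ with probability at most $(1-P-Q)^r$. It is a merger of score at most $s$ with probability at least $(1-Q)^r-(1-P-Q)^r$. Since $1-P-Q\le(1-P)(1-Q)$, the next merger has score greater than $s$ with probability at most $(1-P)^r/(1-(1-P)^r)$.

In the first phase take $s$ to be the score of $(q,q)$. Later, take the score of the two smallest cores. In both cases $P\ge\theta^2/2$, and $r\theta^2\ge(\log n)^2$. A union bound over the mergers gives the first claim. For the sum rule, note that $i+j\le2q$ implies $ij\le q^2$.

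By Lemma~\ref{lem:quantile}, the first phase has lag at most $C\theta n(\log n)^2=Cn/\log n$. Successive mergers of cores satisfy $i_1\le j_1\le i_2\le j_2\le\cdots$, and $i\log(j/i)\le j-i$. So those with $j\le y$ have total lag at most $y$. Each dust vertex acquires lag at most $\log n$ in all. If a core merges with a larger cluster of dust, the lag is at most the size of that cluster, and this happens at most once to each dust vertex. This proves the second claim.

For the third, descend from a component along larger children until the size is at most $5\theta n/2$. Each discarded child has size at most $\theta n/2$ and merged with a cluster at least four times larger. Their total size is therefore at most the lag of the first phase.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
For the second part, Lemma~\ref{lem:good} shows that the total lag up to step $m$ is $o(n)$. So $\lag(A_n)/|A_n|\to0$ in probability, and Proposition~\ref{prop:dyadic} applies.

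For the first part, fix any sequence of records satisfying Lemma~\ref{lem:good}. We check the hypotheses of Proposition~\ref{prop:conv}, and may pass to subsequences in doing so. Consider the binary tree of mergers between cores. The \emph{weight} of a node is its size when it takes part in the next such merger, or $n$ for the root, divided by $2^{\lfloor\log_2n\rfloor}$. The leaves have weight $o(1)$. Since there is little dust, the weight of a parent is the sum of the weights of its children plus $o(1)$.

List the root, then the two nodes of the last merger, then those of the previous one, and so on. As in Huffman's algorithm \cite{Gal}, the weights can be taken non-increasing along this list. Pass to a subsequence along which they converge, to $\xi=b_1\ge b_2\ge\cdots$. The limiting weights of the parents are the sums $b_{2t}+b_{2t+1}$, and these are also non-increasing. Comparing the two sorted lists gives
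\[
b_t=b_{2t}+b_{2t+1}.
\]
If $b_s=b_t$ with $s<t$, then $b_{2s}=b_{2s+1}=b_{2t}=b_{2t+1}$. So the limiting weight of a node determines those of its children. Consequently, the top levels of our tree converge to those of the binary tree with weights $(b_t)$.

The functions $\sum_{2^l\le t<2^{l+1}}2^lb_t\mathbf 1_{I_t}$ form a martingale of non-increasing functions on $[0,1)$. Each varies by a factor of at most $2$, because $b_{2^l}\le2b_{2^{l+1}}\le2b_{2^{l+1}-1}$. Hence $b_t=\int_{I_t}g$ for a non-increasing function $g$ with $\int g=\xi$ and $\sup g\le2\inf g$.

Take a small $y\notin\{b_t\}$, and let $N=\min\{t:b_t<y\}$. The maximal nodes of weight less than $y$ are disjoint clusters, with limiting weights $b_t$ for $N\le t<2N$. The corresponding intervals $I_t$ partition $[0,1)$. Lemmas~\ref{lem:lag} and~\ref{lem:good} give
\[
\sum_{N\le t<2N}b_t\,\|\log_2b_t\|\le5y .
\]
The lengths of the $I_t$ are powers of $2$, so letting $y\to0$ yields $\int g\,\|\log_2g\|=0$. Thus almost all values of $g$ are powers of $2$, which forces $g=g_\xi$ almost everywhere. This gives the first two hypotheses of Proposition~\ref{prop:conv}. The third follows from Lemma~\ref{lem:good}.
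\end{proof}

\section{A bounded number of choices}\label{sec:fixed}

We now fix $\delta$ and a large $r$, use the product rule, and let $n\to\infty$. The argument of Section~\ref{sec:many} no longer applies. Small components are left behind at every scale, and the proportion of vertices in large components tends to zero. Instead we follow a \emph{front} of components of comparable sizes, in the spirit of the ``powder keg'' of \cite{FL}. There are two things to prove. First, the front advances with little lag, and loses only a proportion of its vertices that is exponentially small in $r$. Second, it mixes much faster than it loses vertices. This prevents the losses from gradually removing the components of large diameter.

\subsection{The motion of the front}

Set
\[
D=1000,\quad K=400D^2,\quad\theta=r^{-1/3},\quad a=r^{-2},\quad\beta=e^{-r^{4/5}},\quad\eps=e^{-r/(200DK)} .
\]
Let $X$ and $X'$ be the sizes of the components of two independent uniform vertices in the current graph, and let $\mu$ be their common law. Write $\chi=\E[X]$ for the susceptibility and $\Pi(z)=\Pp(XX'\ge z)$. The selected score is at least $z$ with probability $\Pi(z)^r$. The selected pair has sizes $(i,j)$ with probability at most $r\mu(i)\mu(j)\Pi(ij)^{r-1}$.

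A union $W$ of components, with $M=|W|/n$, is a \emph{front at scale $x$} if:
\begin{itemize}
\item its components have size at least $h=x/K$, and at most $2\theta|W|$ of its vertices lie in components smaller than $x$;
\item $\chi\le20xM$;
\item $\sum_A|A|(|A|/x)^a\le\eps|W|$, where the sum is over the components outside $W$.
\end{itemize}
Initially, $[n]$ is a front at scale $1$.

\begin{prop}\label{prop:stage}
Suppose that, at some step, $W$ is a front at scale $x\le n^{1-\delta}$ with $M\ge n^{-\delta/4}$, and that $Y\subseteq W$ is a union of components. Then, with conditional probability at least $1-2/n$, there is a front $W'$ at scale $Dx$ at a later stopping time, and:
\begin{enumerate}
\item $|W\setminus W'|\le\eps^2|W|$ and $|W'\setminus W|\le Cr\eps|W|$;
\item in the meantime, the vertices of $W$ acquire a total lag of at most $C\theta|W|$;
\item at most $(\log n)^3$ of the steps in between are not mergers;
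\item if $1/4\le|Y|/|W|\le3/4$, then at least $\beta|W|/K$ vertices of $W\setminus Y$ become connected to $Y$.
\end{enumerate}
\end{prop}

We use the following standard consequence of exponential supermartingales. If $0\le s_t\le B$ are adapted variables with conditional means $\bar s_t$, then with probability at least $1-2e^{-(\log n)^2}$, all the partial sums satisfy
\begin{equation}\label{eq:conc}
\tfrac12\sum\bar s_t-B(\log n)^2\le\sum s_t\le2\sum\bar s_t+B(\log n)^2 .
\end{equation}

\begin{proof}[Proof of the first three parts]
Call a component \emph{inner} if it meets $W$, and \emph{outer} otherwise. Every inner component contains at least $h$ vertices of $W$. Let $R$ be the sum of $|A|(|A|/x)^a$ over the outer components. Let $q$ be the least real number that is at least $x$ and such that at least $\theta|W|$ vertices of $W$ lie in components of size at most $q$. The \emph{stage} ends when $q\ge Dx$. Lemma~\ref{lem:quantile} applies with $w=2\theta|W|$ and $b=Dx$, and its bound is $C\theta|W|$.

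We stop early if one of the inequalities
\begin{equation}\label{eq:stop}
\chi\le20DxM,\qquad R\le2\eps|W|,\qquad\#\{\text{inner vertices}\}\le(1+a)|W|
\end{equation}
fails. The estimates below hold up to and including the stopping step, and they will show that we do not stop early.

\emph{The law of the score.} By (\ref{eq:stop}) and the inequality $y^a\le1+ay$, we have $\E[(X/x)^a]\le(1+Ca)M$. Hence
\begin{equation}\label{eq:Pi}
\Pi(z)\le(1+Ca)M^2(x^2/z)^a\qquad\text{and}\qquad\Pi(z)\le\chi^2/z\le CM^2x^2/z .
\end{equation}
Use the first bound for all $r-1$ factors when $i\le x$, and the second for one of the factors when $i>x$. This gives, for $j\ge i$,
\begin{equation}\label{eq:hair}
i\,\Pi(ij)^{r-1}\le CxM^{2r-2}\min\{(i/x)^{1/2},x/i\}\le CxM^{2r-2}\min\{(i/x)^{a},(i/x)^{2a}\}.
\end{equation}

\emph{The length of the stage.} We count forced mergers, as in \cite{RW}. At each step, all $r$ candidates join distinct inner components with probability at least $(M^2-\chi/n)^r\ge M^{2r}/2$. There are at most $KMn/x$ inner components. By (\ref{eq:conc}), the stage therefore lasts at most
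\[
\Delta=8KnM^{1-2r}/x
\]
steps. By (\ref{eq:Pi}), the probability that one of them has score greater than $x^2n^{\delta/4}$ is at most $8Kn(Cn^{-\delta/4})^r\le1/n$. We exclude this event. Since $x/|W|\le n^{-3\delta/4}$, the error terms of (\ref{eq:conc}) are then negligible in the estimates that follow.

By (\ref{eq:hair}), a step fails to be a merger with probability at most $(r/n)\sum_i\mu(i)\,i\,\Pi(i^2)^{r-1}\le CrxM^{2r-1}/n$. Multiplying by $\Delta$ gives $Cr$, and the third part follows.

\emph{Outer components.} Consider the mergers of sizes $i\le j$ in which the smaller component is outer, and let $\kappa\ge0$ be a function of the larger component. By (\ref{eq:hair}), the conditional mean of $i\kappa$ in one step is at most
\[
CrxM^{2r-2}\ \E\big[\min\{(X/x)^a,(X/x)^{2a}\}\,\kappa\,;\ X\text{ outer},\ X'\ge X\big],
\]
where $\kappa$ is evaluated at the component of size $X'$. We use in turn the bounds $\Pp(X'\ge i)\le2M(x/i)^a$, $\E[X']\le CxM$ and $\E[(X'/x)^a;X'\text{ outer}]\le2\eps M$. Summing over the stage, we get
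\begin{equation}\label{eq:outer}
\sum i\le Cr\eps|W|,\qquad\sum ij\le Cr\eps x|W|,\qquad\sum_{\text{both outer}}i\,(j/x)^a\le Cr\eps^2|W| .
\end{equation}
Only mergers of two outer components increase $R$, each by at most $3i(j/x)^a$. So the total increase of $R$ is at most $Cr\eps^2|W|$. An outer component that merges with a smaller inner one has size at least $h$, so it removes at least half its size from $R$. Together with (\ref{eq:outer}), this shows that at most $Cr\eps|W|$ outer vertices become inner. The last two inequalities of (\ref{eq:stop}) therefore persist.

\emph{Improper mergers.} Both $X$ and $X'$ lie in $[h,q]$ with probability at least $\theta^2M^2$, while $\Pi(h^2)\le(1+Ca)M^2$. So $\Pp(XX'>q^2)\le(1-\theta^2/2)M^2$. The selected score $Z$ then satisfies
\[
\E[Z;Z>q^2]\le\big((1-\theta^2/2)M^2\big)^{r-2}\int_0^\infty\min(M^2,\chi^2/z)^2\,dz\le Cx^2M^{2r}e^{-r^{1/3}/3}.
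\]
Summing over the stage,
\begin{equation}\label{eq:improper}
\sum_{\text{improper mergers}}ij\le Ce^{-r^{1/3}/3}x|W| .
\end{equation}
An improper merger has $i\log(j/i)\le\sqrt{ij}\le ij/x$. With Lemma~\ref{lem:quantile}, this proves the second part.

\emph{The susceptibility.} A merger increases $\chi$ by $2ij/n$. Call it \emph{regular} if it is proper and its smaller component is inner with $i\ge q/2$. By Lemma~\ref{lem:quantile}, there are at most $C\theta|W|/x$ proper mergers whose smaller component is inner with $i<q/2$, and each has $ij\le D^2x^2$. Together with (\ref{eq:outer}) and (\ref{eq:improper}), this shows that the mergers that are not regular increase $\chi$ by at most $C\theta xM$.

A regular merger has $j\le4i$. The successive sizes $i\le Dx$ at which a given vertex lies in the smaller component at least double, so their sum is at most $2Dx$. Hence the regular mergers have $\sum ij\le8Dx(1+a)|W|$. It follows that $\chi\le17DxM$ throughout, and we never stop early.

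At the end of the stage, $\chi\ge(1-\theta)DxM$. So the regular mergers have $\sum ij\ge Dx|W|/4$, and there are at least $|W|/(4Dx)$ of them. Each has score at least $x^2/4$. By (\ref{eq:conc}), the sum over the steps of the stage satisfies
\begin{equation}\label{eq:clock}
\sum_t\Pi_t(x^2/4)^r\ge\frac{|W|}{10Dx}.
\end{equation}

\emph{Stragglers.} Let $S$ count the vertices of $W$ in components smaller than $Dh$. At all times, at least $|W|/2$ vertices lie in components of size in $[x,80Dx]$, by (\ref{eq:stop}). A pair formed from one component of each kind has score less than $80D^2xh<x^2/4$. Since $\Pi(x^2/4)\le2M^2$, a given inner component smaller than $Dh$ therefore joins one of size at least $x$ with probability at least
\[
r\cdot\frac{2h}n\cdot\frac M2\cdot\Pi(x^2/4)^{r-1}\ge\frac{rh}{2|W|}\,\Pi(x^2/4)^r .
\]
By (\ref{eq:clock}), the right-hand side sums to at least $r/(20DK)$. While $S\ge\eps^2|W|$, the relative decrease of $S$ in one step is at most $2Dh/(\eps^2|W|)\le n^{-\delta/2}$. If this remained so throughout the stage, then (\ref{eq:conc}) applied to the relative decreases would give $S\le e^{-r/(50DK)}|W|<\eps^2|W|$ at its end. So $S\le\eps^2|W|$ at the end in any case.

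Let $W'$ be the union of the inner components of size at least $Dh$. The first part of the proposition follows, as do the first two conditions for $W'$ to be a front at scale $Dx$. The discarded inner components hold at most $D\eps^2|W|$ vertices. So the sum in the third condition is at most
\[
D^{-a}(\eps+Cr\eps^2)|W|+D\eps^2|W|\le\eps|W'| ,
\]
because $D^{-a}\le1-a$ and $r\eps$ is much smaller than $a$.
\end{proof}

\begin{proof}[Proof of the fourth part]
Call an inner component \emph{red} if all its vertices from $W$ lie in $Y$, \emph{blue} if none does, and \emph{purple} otherwise. Each merger of a red and a blue component connects at least $h$ new vertices of $W\setminus Y$ to $Y$. So it suffices to show that there are at least $\beta|W|/x$ such mergers. Suppose that there are fewer. This also bounds the number of purple components. Since $\sum_A|A|^2=n\chi\le Cx|W|$, the Cauchy--Schwarz inequality shows that they hold at most $C\sqrt\beta|W|$ vertices.

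Let $\zeta=r^{-1/4}$. Let $q^+\ge q$ be the least size such that at least $4\zeta|W|$ vertices of $W$ lie in components of size at most $q^+$. Say that a color is \emph{available} if at least $\zeta|W|$ vertices of $W$ lie in components of that color and of size at most $q^+$.

Suppose that blue is available, and that the red components of size at most $q^+$ hold $yn$ vertices. By (\ref{eq:Pi}), the next step is a proper merger of two red components with probability at most $CryM^{2r-1}$. By considering the first candidate, it is a merger of a red and a blue component with probability at least
\[
y\,\zeta M\,\Pi((q^+)^2)^{r-1}\ge y\,\zeta\,(1-4\zeta)^{2r-2}M^{2r-1}.
\]
The ratio of the second bound to the first is at least $e^{-Cr^{3/4}}$, which is much larger than $\beta$. The same holds with the colors exchanged. By (\ref{eq:conc}), we obtain a contradiction if we can find $c\zeta|W|/x$ proper mergers within one color, at steps when the other color is available.

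Choose $u$ uniformly in $[200x,400x]$. When an inner component merges with an outer one of size $s$, the expected number of vertices of $W$ whose component size passes $u$ is at most $2s$. So we may fix $u$ for which such mergers carry at most $Cr\eps|W|$ vertices of $W$ past $u$ during the stage.

For each of red and blue, count the vertices of $W$ in components of that color and of size at most $u$. Both counts are non-increasing. They start above $|W|/4-|W|/10$, since $\chi\le20xM$, and they end below $\theta|W|$, since $u<Dx$. Suppose, by symmetry, that the red count is the first to fall to $\zeta|W|$. Consider the steps at which it lies in $(\zeta|W|,2\zeta|W|]$.

Blue is available at each of these steps. This is clear if $q^+\ge u$. Otherwise, among the vertices of $W$ in components of size at most $q^+$, at most $2\zeta|W|$ are red and at most $\zeta|W|$ are purple. During these steps the red count drops by at least $\zeta|W|-2u$. At most $C(r\eps+\sqrt\beta)|W|$ of this drop is due to outer components or to a change of color. The rest is due to mergers of two red components, each of which contributes at most $2u$. By (\ref{eq:improper}), at most $Ce^{-r^{1/3}/3}|W|/x$ of those are improper. This leaves the required $c\zeta|W|/x$ mergers.
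\end{proof}

\subsection{The growth of distances}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Apply Proposition~\ref{prop:stage} repeatedly, with the sets $Y$ specified below. We obtain fronts $W_i$ at all scales $D^i\le n^{1-\delta}$, with probability tending to one. They satisfy $|W_i|\ge(1-\eps^2)^in\ge nD^{-\eps i}$, so the hypothesis on $M$ is preserved.

For a cluster $A$, let $\phi(A)=\log(|A|^\gamma/e(A))\ge0$. This is a function of the genealogy. Say that $W_i$ is \emph{$\phi$-good} if components with $\phi(A)\le\phi$ contain at least half of its vertices. Then $W_0$ is $0$-good. Let $J=\lceil K/\beta\rceil$ and $L=(r+1)J$. We claim that
\begin{equation}\label{eq:block}
\text{if $W_i$ is $\phi$-good, then $W_{i+L}$ is $(\phi+C\theta L)$-good.}
\end{equation}
Since $Lr\eps\to0$ as $r\to\infty$, only an arbitrarily small proportion of the front changes during these $L$ stages.

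Consider the first $rJ$ stages. By Proposition~\ref{prop:stage} and Markov's inequality, at least $0.44|W_i|$ vertices start in components with $\phi(A)\le\phi$, remain in the front, and acquire lag at most $C\theta rJ$. Let $\mathcal A$ be the family of components of $W_{i+rJ}$ in which these vertices form a proportion at least $1/10$. This family covers at least a third of $W_{i+rJ}$. By (\ref{eq:lag}), its members satisfy
\[
\phi(A)\le\phi+C\theta rJ+\log10 .
\]

In each of the next $J$ stages, let $Y$ be the union of the components of the front that contain a member of $\mathcal A$. In one stage, the proportion of the front that lies in $Y$ decreases by at most $Cr\eps$. It increases by at least $\beta/(2K)$ if it lies in $[1/4,3/4]$. So it is at least $0.7$ in $W_{i+L}$.

By the bound on $\chi$, components larger than $200D^{i+L}$ hold at most a tenth of $W_{i+L}$. Hence at least half of $W_{i+L}$ lies in components $B$ of size at most $200D^{i+L}$ that contain some $A\in\mathcal A$. By (\ref{eq:rec}), $e(B)\ge e(A)|A|/|B|$. Since $|A|\ge D^{i+rJ}/K$, we get
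\[
\phi(B)\le\phi(A)+2\log(200KD^J)\le\phi(A)+CJ .
\]
This proves (\ref{eq:block}), because $J\le L/r$.

Given $k$, let $i$ be the largest multiple of $L$ for which $x=D^i\le k/200$. Then $k/x$ is bounded in terms of $r$. By (\ref{eq:block}), $W_i$ is $(\kappa\log x)$-good, where $\kappa=C\theta$. We take $r$ so large that $\kappa\le\delta/10$. At least $|W_i|/(500x)\ge n^{\delta/2}$ components of $W_i$ have size in $[x/K,200x]$ and satisfy $e(A)\ge x^{-\kappa}|A|^\gamma$. At most $C(\log n)^4$ of them contain an edge added at a step that was not a merger. The others are trees in $G_m$.

Now condition on the record. These trees are independent. By Lemma~\ref{lem:mgf} and the Paley--Zygmund inequality, each of them has diameter at least $e(A)/2-1$ with probability at least $cx^{-2\kappa}$. By Chernoff's bound, simultaneously for all $i$, at least
\[
cx^{-2\kappa}|W_i|\ge cnx^{-2\kappa-\eps}
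\]
vertices lie in such trees with diameter at least $cx^{\gamma-\kappa}-1$. For $k\ge k_0$ these two quantities exceed $nk^{-\delta}$ and $k^{\gamma-\delta}$. Finally, the largest component has size at most $\sqrt{n\chi}\le\sqrt{20nx}\le n^{1-\delta/2}$.
\end{proof}

\section{Concluding remarks}

The Erd\H{o}s--R\'enyi process and the explosive processes of Theorem~\ref{thm:limit} both place their edges uniformly within the components that they join. They differ only in the sizes of those components, and this changes the diameter exponent of a large component from $1/2$ to $\log_2(3/2)$. By Theorem~\ref{thm:upper}, no size rule can push it further.

The main open problem is the product rule with a small number of choices. We expect each fixed $r$ to have its own exponent and its own self-similar limit. Theorems~\ref{thm:upper} and~\ref{thm:fixed} leave $\gamma$ as the only possible limit of these exponents as $r\to\infty$. Identifying the limit object for a fixed $r$ would seem to require convergence of the size distribution within the front, which our arguments avoid.

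We made no attempt to optimize the power of $\log n$ in Theorem~\ref{thm:limit}. The periodicity in $\log_2n$ appears because, with that many choices, the sizes stay close to powers of two. When $r$ grows more slowly they may spread out over each octave. It would be interesting to know whether $T_n$, suitably rescaled, then converges along the full sequence of integers.

\end{document}
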